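\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\bL}{\mathbb L}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fil}{Fil}
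\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{Symbols, polylogarithms and the $K$-theory of local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
Let $R$ be a strictly henselian local ring, possibly singular, non-reduced or of mixed characteristic. We show that the rational motivic complexes of $R$, taken modulo symbols in the derived sense, have no cohomology above degree one. We also show that the motivic Lie coalgebra of $R$ is spanned by multiple polylogarithms and is cofree modulo weight one. Thus Goncharov's universality and freeness conjectures hold \'etale locally on every scheme, and there the $K(\pi,1)$-conjecture reduces to Beilinson--Soul\'e vanishing. The vanishing above degree one extends to the relative theory of every ideal. It holds integrally up to torsion whose exponent depends only on the weight.
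\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Milnor symbols form the simplest part of higher $K$-theory, the part described by 0-cycles. Bloch and Esnault \cite{BE} carried this picture over to non-reduced rings. Gupta and Krishna \cite{GK} treated the rings $A[t]/(t^m)$, where $A$ is regular, semi-local and essentially of finite type over a field of characteristic zero. They proved that additive 0-cycles compute the relative Milnor $K$-theory of these rings. They also proved that this exhausts the relative Quillen $K$-theory once $m$ is allowed to vary in a pro-system.

For a fixed ring, symbols are not enough. Already $K_3(\Q[t]/(t^2),(t))$ is non-zero while its Milnor part vanishes. For fields, the conjectures of Beilinson, Bloch--K\v r\'\i\v z \cite{BK} and Goncharov \cite{G1} predict what has to be added. Rational $K$-theory should be the cohomology of a Lie coalgebra (the $K(\pi,1)$-conjecture). This coalgebra should be spanned by multiple polylogarithms (universality). It should become cofree when the units are divided out (freeness). Analogues over the dual numbers were proposed in \cite{BE} and \cite{G2}.

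\subsection{Main results and consequences}
Our aim is to find what replaces the theorem of Gupta and Krishna for an arbitrary ring and a fixed ideal, locally in the \'etale topology.

For a local ring $R$, let $\Z(n)(R)$ be its motivic complexes (see \S\ref{sec:mot}), so that $H^i(\Q(n)(R))=K_{2n-i}(R)^{(n)}_\Q$ and $\Z(1)(R)=R^\times[-1]$. We define the motivic complexes \emph{modulo symbols} by the derived tensor product
\[
\bigoplus_n\ov\Z(n)(R)=\Big(\bigoplus_n\Z(n)(R)\Big)\otimes_{\Sym(\Z(1)(R))}\Z,
\]
where $\Sym$ is the free $E_\infty$-algebra. We put $\ov\Q(n)=\ov\Z(n)\otimes\Q$.

The algebra $\sA(R)=\bigoplus_n\Q(n)(R)$ has a minimal model. Let $V^i_n(R)$ be its space of generators of degree $i$ and weight $n$. The \emph{motivic Lie coalgebra} is $\sL(R)=\bigoplus_nV^1_n(R)$, and we put $\ov\sL=\sL/\sL_1$. The $K(\pi,1)$-conjecture says that $V^i=0$ for $i\ne1$. Its part $i\le0$ is the Beilinson--Soul\'e vanishing conjecture.

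Multiple polylogarithms enter in the form of Goncharov's correlators $\Cor(x_0,\dots,x_n)\in\sL_n(R)$. These are defined when each $x_i-x_j$ is zero or a unit.

\begin{thm}\label{thm:main}
Let $R$ be a strictly henselian local ring, or a local $\F_p$-algebra whose residue field is not algebraic over $\F_p$. Then the following hold for all $n\ge1$.
\begin{enumerate}
\item $V^i_n(R)=0$ for $i\ge2$.
\item $\sL_n(R)$ is spanned by correlators.
\item The Lie coalgebra $\ov\sL(R)$ is cofree.
\item $H^i(\ov\Q(n)(R))=0$ for $i\ge2$.
\end{enumerate}
\end{thm}

No finiteness or regularity is assumed. For an ideal $\fa$, let $\ov\Z(n)(R,\fa)$ be the fiber of $\ov\Z(n)(R)\to\ov\Z(n)(R/\fa)$.

\begin{thm}\label{thm:rel}
Let $\fa$ be a proper ideal of a strictly henselian local ring $R$.
\begin{enumerate}
\item $H^i(\ov\Q(n)(R,\fa))=0$ for $i\ge2$.
\item The map $\sL_n(R)\to\sL_n(R/\fa)$ is surjective. Its kernel is spanned by the differences $\Cor(x_0,\dots,x_n)-\Cor(y_0,\dots,y_n)$ with $x_i\equiv y_i\pmod\fa$.
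\end{enumerate}
\end{thm}

The relative $K$-groups of a nilpotent ideal are torsion when $p$ is nilpotent in $R$, and then Theorem~\ref{thm:rel} says nothing about them. The next result covers this case as well.

\begin{thm}\label{thm:int}
For every $n\ge1$ there is an integer $e(n)\ge1$ which kills $H^i(\ov\Z(n)(R))$ and $H^i(\ov\Z(n)(R,\fa))$ for all $i\ge2$, all strictly henselian local rings $R$ and all proper ideals $\fa\subset R$.
\end{thm}

For $n\ge2$, let $P_n(R)$ be the kernel of the cobracket on $\ov\sL_n(R)$.

\begin{cor}\label{cor:complex}
Let $A$ be a henselian local ring, for instance a field. Let $R$ be its strict henselization, with Galois group $\Gamma$. Let $n\ge2$, and assume that $K_m(R)^{(j)}_\Q=0$ for $1\le j\le n$ and $m\ge2j$. Then $K_{2n-i}(A)^{(n)}_\Q$ is the $i$-th cohomology of the $\Gamma$-invariants of the complex
\[
P_n(R)\to P_{n-1}(R)\otimes R^\times_\Q\to\cdots\to P_2(R)\otimes\Lambda^{n-2}R^\times_\Q\to\Lambda^nR^\times_\Q,
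\]
placed in degrees $1,\dots,n$.
\end{cor}

The hypothesis holds in all weights for $A=F[t]/(t^m)$ with $F$ a number field. This follows from Borel's theorem and the comparison with cyclic homology (see \cite[\S8]{GK} and \cite{U}).

We now describe the earlier work on which we draw. For number fields, the $K(\pi,1)$ and freeness conjectures follow from Borel's theorem. Universality for number fields was recently proved by Kupers, Rudenko and Sierra \cite{KRS2}. For truncated polynomial rings, the theory in weight two is due to Bloch--Esnault and \"Unver; see \cite{U}.

One half of our proof uses the rank filtration of Rognes \cite{Ro} and a connectivity estimate of the kind found in \cite{GKRW}. For fields, the Koszul property in Lemma~\ref{lem:koszul} is proved in \cite{MNP}. The cycles of \S\ref{sec:cycles}, and the relations between them, are modeled on those of \cite{CRR} and \cite{KRS1}.

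The other half uses Malkin's shuffle relation \cite{Ma}. The idea of separating polylogarithms by distribution relations and a Vandermonde determinant is from \cite{CGRR}. The special role of polylogarithms with one block of zeros appears there and in \cite{CRR}.

Over a ring which is not a field there is a further obstacle. Two points can be congruent without being equal, and their correlators are then undefined. We get around this by a moving lemma (Lemma~\ref{lem:move}) and a nilpotence lemma for tensor products (Lemma~\ref{lem:nil}).

\subsection{Comments and questions}
We prove nothing about Beilinson--Soul\'e vanishing. Nor do we show that $P_n$ is spanned by classical polylogarithms, as Goncharov's depth conjecture predicts for fields.

In characteristic zero our proof needs roots of units. It therefore reaches a field such as $\mathbb C(x,y)$ only through Galois descent, as in Corollary~\ref{cor:complex}.

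\begin{ques}
Does Theorem~\ref{thm:main} hold for every local ring with infinite residue field?
\end{ques}

\subsection{An outline of the paper}
Sections~\ref{sec:prelim} and \ref{sec:cor} set up the Lie coalgebra and the correlators. In \S\ref{sec:cofree} we show that correlators modulo weight one have no cohomology above degree one. In \S\ref{sec:st} and \S\ref{sec:rank} we show that $K$-theory produces no generators of positive degree other than correlators. The two statements are combined in \S\ref{sec:proof} by induction on the weight. Theorem~\ref{thm:int} is deduced in \S\ref{sec:int} by a compactness argument.

\section{The motivic Lie coalgebra}\label{sec:prelim}

\subsection{Notations}
Rings are commutative, and they have connected spectrum until \S\ref{sec:int}. We write $K(R)$ for connective $K$-theory. Chains and homology have rational coefficients. For a Lie coalgebra $\sC$ and a comodule $E$, we write $H^*(\sC,E)$ for the cohomology of the Chevalley--Eilenberg complex $\Lambda^*\sC\otimes E$. The residue field of a local ring is denoted by $\kappa$.

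\subsection{The motivic complexes}\label{sec:mot}
We let $\Z(n)$ be the left Kan extension of motivic cohomology from smooth $\Z$-algebras to all rings. We use the following facts; see \cite[\S7.1]{BEM}, \cite{Bo} and \cite[\S14.2]{CD}.

\begin{enumerate}
\item[(M1)] The $\Z(n)$ form a graded $E_\infty$-algebra and commute with filtered colimits. The complex $\Z(n)[2n]$ is the $n$-th graded piece of a natural filtration $\Fil^\bullet K$. The Adams operation $\psi^q$ acts on $\Fil^\bullet K[1/q]$, by $q^n$ on the $n$-th graded piece.
\item[(M2)] If $R$ is local, then $\Z(1)(R)=R^\times[-1]$ and $\Fil^nK(R)$ is $n$-connective.
\item[(M3)] The Chern character is a natural equivalence of $E_\infty$-rings $K(R)_\Q\simeq\bigoplus_n\Q(n)(R)[2n]$.
\end{enumerate}
For local rings, $\Z(n)$ is the truncation in degrees $\le n$ of the motivic cohomology of Elmanto--Morrow and Bouis \cite{EM}, \cite{Bo}.

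Tensoring with free modules of rank one gives an action of $B=BR^\times$ on $K(R)$. The algebra $\Q[B]$ is free on $R^\times_\Q[1]$. The map $R^\times_\Q[1]\to K(R)_\Q$ factors naturally through weight one. Indeed, squaring acts by $2$ on the source and by $2^j$ on $H^{2j}(B\G_m,\Q(j))=\Q c_1^j$. Hence there is a natural map from the homotopy orbits
\begin{equation}\label{eq:orbits}
(K(R)_\Q)_{hB}\longrightarrow\bigoplus_n\ov\Q(n)(R)[2n],
\end{equation}
and it is an equivalence when $R$ is local.

\subsection{The minimal model}
Let $\bL_n(R)$ be the weight $n$ part of the derived indecomposables of the augmented algebra $\sA(R)$. Then $V^i_n=H^i(\bL_n)$. The minimal model is $(\Sym V,d)$, with $dV\subset\Sym^{\ge2}V$. The component $V^1\to\Lambda^2V^1$ of $d$ is the cobracket $\delta$ of $\sL$, and it is functorial in $R$.

The algebra $\bigoplus_n\ov\Q(n)$ has minimal model $\Sym(\bigoplus_{n\ge2}V_n)$. In particular, there is a natural map $\ov\Q(n)\to\bL_n$ for $n\ge2$.

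Suppose that $H^i(\Q(j)(R))=0$ for $i\le0$ and $1\le j\le n$. By induction on the weight, $V^{\le0}_j=0$ for $j\le n$. It follows that $H^1(\Q(n)(R))$ is the kernel of $\delta$ on $\sL_n(R)$.

By Borel's theorem, $\Q(n)(\Z)$ is concentrated in degree one for $n\ge1$. Hence so is $\bL_n(\Z)$.

\section{The motivic correlators}\label{sec:cor}

\subsection{Correlators over a ring}
The next lemma transports identities from number fields to other rings.

\begin{lem}\label{lem:univ}
Let $O=\Z[\mu_N,1/N]$, with fraction field $F$. Let $U$ be the complement, in a split torus over $O$, of finitely many hypersurfaces $\zeta z^m=1$ with $\zeta\in\mu_N$ and $m\ne0$. Then $\sL(U)\to\sL(F)$ is injective for some $F$-point of $U$.
\end{lem}

\begin{proof}
Consider the range $i\le0$, $n\ge1$, together with $i=1$, $n\ge2$. We claim that $H^i(U,\Q(n))=H^i(O,\Q(n))$ in this range.

Work first over $\ov\Q$ or $\ov\F_p$, with complements of translates of subtori of codimension one. For the torus itself, the analogous claim follows from the theorems of Borel and Quillen. Now remove the divisors one at a time. Each is again such a complement, of smaller dimension. By induction it has no cohomology in negative degrees, and none in degree zero and positive weight. So the localization sequence shows that nothing changes in our range. The claim follows by Galois descent and by localization along the closed fibers of $U$.

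Thus the kernel of $\delta$ on $\sL_n(U)$ is $H^1(O,\Q(n))=H^1(F,\Q(n))$ for $n\ge2$. The units of $U$ form a finitely generated group. By N\'eron's specialization theorem, some $F$-point makes $\sL_1(U)\to F^\times_\Q$ injective. A map of positively graded Lie coalgebras which is injective on $\ker\delta$ is injective.
\end{proof}

Let $C_m\subset\mathbb A^m_\Z$ be the configuration space of $m$ distinct points. It is the product of $\mathbb A^1$ with a scheme as in Lemma~\ref{lem:univ}.

By \cite{Le}, mixed Tate motives over $C_m\otimes\Q$ are the representations, in mixed Tate motives over $\Q$, of the motivic fundamental group of \cite{DG}. So the fundamental Lie algebras of the fibers of $C_{m+1}\to C_m$, based at a tangent vector at infinity, form a pro-object of this category. Goncharov's construction \cite{G3}, recalled in \cite{Ma}, attaches to it elements $\Cor(x_{i_0},\dots,x_{i_n})\in\sL_n(C_m\otimes\Q)$. Their values at points over number fields are the usual motivic correlators. They are cyclically symmetric. We have $\Cor(x,y)=\log(x-y)$ for $x\ne y$, $\Cor(x,x)=0$, and, with indices modulo $n+1$,
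\begin{equation}\label{eq:cobr}
\delta\Cor(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}\Cor(x_j,\dots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\dots,x_{j+n}).
\end{equation}

For $n\ge2$, the map $H^i(C_m,\Q(n))\to H^i(C_m\otimes\Q,\Q(n))$ is bijective for $i=1$ and injective for $i=2$. So \eqref{eq:cobr} and induction show that the correlators lie in $\sL(C_m)$. By pull-back we obtain $\Cor(x_0,\dots,x_n)\in\sL_n(R)$ whenever all $x_i-x_j$ are zero or units in $R$.

Let $n\ge2$. The correlators are invariant under affine transformations, and they vanish if all entries but at most one are equal. This holds over number fields (see \cite{CMRR}), and hence in general by Lemma~\ref{lem:univ}.

\begin{lem}\label{lem:conf}
The space $\sL_n(C_m)$ is spanned by $\sL_n(\Z)$ and the elements $\Cor(x_j,x_{i_1},\dots,x_{i_n})$ with all $i_r<j$.
\end{lem}

\begin{proof}
The $\sA(C_{j-1})$-module $\sA(C_j)$ is free on $1$ and the $\log(x_j-x_i)$, $i<j$. So the relative indecomposables are those of the square-zero algebra $\Q\oplus\Q^{j-1}[-1]$. They form the cofree Lie coalgebra on $j-1$ letters, in degree one. By induction $V(C_j)$ lies in degree one, and $\sL(C_j)/\sL(C_{j-1})$ is this cofree coalgebra. By \eqref{eq:cobr}, the element $\Cor(x_j,x_{i_1},\dots,x_{i_n})$ maps to the class of the word $i_1\cdots i_n$.
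\end{proof}

\subsection{Words}\label{sec:words}
Until the end of \S\ref{sec:cofree}, we let $R$ be a local ring such that $\kappa$ is not algebraic over a finite field. We fix a prime $\ell$ and assume one of the following.
\begin{enumerate}
\item[(a)] $\ell\in R^\times$, the ring $R$ contains primitive $\ell^r$-th roots of unity for all $r$, and every unit is an $\ell$-th power. Let $\mu$ be the group of $\ell$-power roots of unity in $R$.
\item[(b)] $\ell R=0$. Let $\mu=\{1\}$.
\end{enumerate}

A \emph{letter} is a pair $(u,j)$ with $u\in R^\times$ and $j\ge1$. A word $w=(u_1,j_1)\cdots(u_r,j_r)$ has \emph{length} $|w|=\sum j_i$. Its \emph{vertices} are $y_i=u_1\cdots u_i$ for $0\le i\le r$, and its \emph{ratios} are the $y_i/y_{i'}$.

We call $w$ \emph{admissible} if each ratio either lies in $\mu$ or has infinite order in $\kappa^\times$. Distinct vertices then differ by units. For $w$ admissible and non-empty, and for $k\ge1$, put
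\[
[w]_k=\Cor(0^k,y_0,0^{j_1-1},y_1,\dots,0^{j_r-1},y_r)\in\sL_{k+|w|}(R),
\]
where $0^k$ is a string of $k$ zeros.

The quasi-shuffle product has the empty word $1$ as its unit. For letters $a,b$ and words $x,y$, it is given by
\[
ax*by=a(x*by)+b(ax*y)-(a\diamond b)(x*y),\qquad(u,j)\diamond(u',j')=(uu',j+j').
\]
Deconcatenation is multiplicative for this product \cite{Ho}.

We call $x$ and $y$ \emph{compatible} if, for all ratios $\alpha$ of $x$ and $\beta$ of $y$, either $\alpha,\beta\in\mu$ or $\alpha\beta$ has infinite order in $\kappa^\times$. Each vertex of a word in $x*y$ is a vertex of $x$ times a vertex of $y$. So all these words are admissible when $x$ and $y$ are compatible. Admissibility and compatibility pass to consecutive subwords.

For a power $N$ of $\ell$, define an operator $\rho_N$, letter by letter, and a number $t_N$ by
\begin{align*}
\rho_N(u,j)&=N^{j-1}\sum_{v^N=u}(v,j),& t_N&=N^{-1}&&\text{in case (a)},\\
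\rho_N(u,j)&=N^{-j}(u^N,j),& t_N&=N&&\text{in case (b)}.
\end{align*}
This operator preserves length and admissibility, and it commutes with deconcatenation.

\begin{lem}\label{lem:rel}
Let $w$ be admissible and let $x,y$ be compatible, all non-empty. For $k\ge1$ we have
\[
[\rho_Nw]_k=t_N^k[w]_k,\qquad[x*y]_k=[x]_{k+|y|}+[y]_{k+|x|}.
\]
\end{lem}

\begin{proof}
Over number fields, the first identity in case (a) is the distribution relation, and the second is Malkin's second shuffle relation; both are in \cite{Ma}. In his notation, $[w]_k=\Cor^*(y_r^{-1}|k,\,u_1|j_1-1,\dots,u_r|j_r-1)$. His only excluded case has no zero entries, so it does not occur for $k\ge1$.

Choose representatives $z_a$ and $z'_b$ for the vertices of $x$ and of $y$ modulo $\mu$. Up to scaling, all non-zero entries in the second identity have the form $\zeta z_az'_b$ with $\zeta\in\mu$. By compatibility, formally distinct monomials of this form differ by units of $R$. So the identity is pulled back from a scheme $U$ as in Lemma~\ref{lem:univ}, where it holds by that lemma. The same argument applies to the first identity in case (a).

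In case (b), it suffices to show that Frobenius acts by $\ell^n$ on $\sL_n(C_m\otimes\F_\ell)$. This is clear for $n=1$. It follows in general because, by the proof of Lemma~\ref{lem:univ}, $\delta$ is injective there for $n\ge2$.
\end{proof}

\begin{lem}\label{lem:move}
Let $x,y$ be admissible. For all large $N$, every word occurring in $\rho_Nx$ is compatible with $y$.
\end{lem}

\begin{proof}
A ratio of an admissible word lies in $\mu$ if and only if it vanishes in $\kappa^\times\otimes\Q$. In this vector space, the ratios of the words in $\rho_Nx$ are the $t_N\alpha$, with $\alpha$ a ratio of $x$. Unless $\alpha=\beta=0$, the equation $t_N\alpha+\beta=0$ holds for at most one $N$.
\end{proof}

\section{The cohomology of correlators}\label{sec:cofree}

For $j\ge2$, let $D_d\sL_j\subset\sL_j(R)$ be spanned by the $[w]_k$ of weight $j$ with $|w|\le d$. Thus $D_0=0$, and the filtration stops at $D_{j-1}\sL_j$.

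\begin{prop}\label{prop:cofree}
Let $n\ge2$. Assume that $\sL_j=D_{j-1}\sL_j$ for $2\le j<n$. Then the subcoalgebra $\sM=\bigoplus_{2\le j\le n}D_{j-1}\sL_j$ of $\ov\sL(R)$ satisfies $H^i(\sM,\Q)=0$ in weights $\le n$, for all $i\ge2$.
\end{prop}

We keep this assumption throughout the section.

\subsection{The graded cobracket}

\begin{lem}\label{lem:gr}
The filtration $D$ is compatible with the cobracket of $\sM$. In $\gr^D\sM$ we have
\begin{equation}\label{eq:decon}
\delta[w]_k=\sum_{w=w'w''}\ \sum_{a+b=k}[w'']_a\wedge[w']_b,
\end{equation}
where $w',w''$ are non-empty and $a,b\ge1$.
\end{lem}

\begin{proof}
Write $[w]_k=\Cor(0^k,x_0,\dots,x_d)$ with $d=|w|$, and call the first $k$ entries the block. If $a\ge1$, then the class of $\Cor(0^a,x_{i_0},\dots,x_{i_e})$ in $\ov\sL$ lies in $D_e$. By cyclic symmetry it lies in $D_{e-1}$ if $x_{i_0}$ or $x_{i_e}$ is zero.

A term of \eqref{eq:cobr} is given by an entry, which both factors share, and a gap between two neighboring entries. There are three cases.

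Suppose that the entry lies in the block. Both factors then contain a zero of the block, and they divide $x_0,\dots,x_d$ between them. So the term vanishes or has filtration at most $d-1$.

Suppose that the entry is some $x_i$ and the gap is not inside the block. One factor then misses the block. If its weight is $j$, it lies in $D_{j-1}$ by assumption, or vanishes in $\ov\sL$ if $j=1$. The other factor lies in $D_{d-j}$. Again the term has filtration at most $d-1$.

Suppose finally that the entry is $x_i$ and the gap is inside the block. The term is $\Cor(0^a,x_i,\dots,x_d)\wedge\Cor(0^b,x_0,\dots,x_i)$ with $a+b=k$. It vanishes if $i$ is $0$ or $d$, and it has filtration at most $d-1$ if $x_i=0$. The remaining terms give \eqref{eq:decon}.
\end{proof}

\subsection{A nilpotence lemma}

\begin{lem}\label{lem:nil}
Let $\fh=\bigoplus_{d\ge1}\fh_d$ be a finite-dimensional graded Lie algebra over $\Q$. Let $E,M_1,M_2,\dots$ be finite-dimensional non-negatively graded modules, on which $\fh_d$ lowers degrees by $d$. Assume that each $M_j$ has degree zero part $\Q\cdot1$, and that no non-zero element of $\fh_d$ kills the degree $d$ part of $M_j$. Then every class in $H^i(\fh,E)$ with $i\ge1$ dies in $H^i(\fh,M_m\otimes\cdots\otimes M_1\otimes E)$ for some $m$.
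\end{lem}

\begin{proof}
We induct on $\dim\fh$, the case $\fh=0$ being clear. Let $d$ be minimal with $\fh_d\ne0$. A non-zero linear form on $\fh_d$, extended by zero, is a character $\chi$ of $\fh$. Its kernel $\fn$ inherits the hypothesis. After absorbing finitely many $M_j$ into $E$, we may therefore assume that the class dies on $\fn$.

Let $\xi\in\fh$ act on $\Q[t]$ by $\chi(\xi)\partial_t$. Evaluation at $t=0$ gives an isomorphism $H^*(\fh,\Q[t]\otimes E)\cong H^*(\fn,E)$. This follows from the Hochschild--Serre sequence, since $\fh/\fn$ acts nilpotently on $H^*(\fn,E)$. So the class dies in $H^i(\fh,\Q[t]_{\le r}\otimes E)$ for some $r$.

By hypothesis there is $s_j\in M_j$ of degree $d$ with $\xi s_j=\chi(\xi)\cdot1$ for all $\xi\in\fh$. Let $e_a\in M_r\otimes\cdots\otimes M_1$ be the $a$-th elementary symmetric tensor in $s_1,\dots,s_r$. Then $\xi e_a=(r-a+1)\chi(\xi)e_{a-1}$. Hence $t^a\mapsto\binom ra^{-1}e_a$ is a map of modules $\Q[t]_{\le r}\to M_r\otimes\cdots\otimes M_1$ which preserves $1$. This finishes the proof.
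\end{proof}

\subsection{Proof of Proposition~\ref{prop:cofree}}
Let $\sF$ be the vector space with basis $\langle w\rangle_k$, for $w$ admissible and non-empty and $k\ge1$. Formula \eqref{eq:decon} makes it a Lie coalgebra, graded by the length $|w|$ and by the weight $k+|w|$. By Lemma~\ref{lem:gr}, its part of weight $\le n$ maps onto the coalgebra $\gr^D\sM$.

Let $\sC$ be the quotient of $\sF$ by the kernel of this map and by the elements
\[
\langle w\rangle_k\quad(k>n|w|),\qquad\langle\rho_Nw\rangle_k-t_N^k\langle w\rangle_k,\qquad\langle x*y\rangle_k,
\]
where $x,y$ are compatible and non-empty. Each of these three families spans a coideal. For the first, this is clear from \eqref{eq:decon}. The second consists of differences of two coalgebra endomorphisms. For the third, deconcatenation is multiplicative, and the terms coming from $x\otimes y$ and $y\otimes x$ cancel in $\Lambda^2\sF$.

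So $\sC$ is a Lie coalgebra. By Lemma~\ref{lem:rel}, it agrees with $\gr^D\sM$ in weights $\le n$. The filtration $D$ is finite, so it suffices to prove that $H^i(\sC,\Q)=0$ for $i\ge2$.

Put $\ev(w)=\sum_k\langle w\rangle_k\in\sC$, which is a finite sum. Let $T$ be the span of all admissible words, including $1$. By \eqref{eq:decon}, $T$ is a $\sC$-comodule on which $\xi\in\sC^*$ acts by
\[
\xi w=\sum_{w=w'w'',\ w'\ne1}\xi(\ev w')\,w''.
\]
In view of the sequence $0\to\Q\to T\to T/\Q\to0$, it is enough to show that
\begin{equation}\label{eq:acyclic}
H^i(\sC,T')=0\qquad\text{for } i\ge1\text{ and }T'\in\{T,\ T/\Q\}.
\end{equation}

We define a partial action of $T$ on $T'$. For $T'=T$, put $x\cdot y=x*y$ when $x$ and $y$ are compatible. For $T'=T/\Q$, put $x\cdot(ya)=(x*y)a$ when $a$ is a letter and $x$ is compatible with $ya$. The results are admissible, and $1$ acts as the identity. The map $\ev$ kills products of compatible non-empty words, and $\xi(ya)=(\xi y)a$ in $T/\Q$. So in both cases
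\begin{equation}\label{eq:leibniz}
\xi(x\cdot y)=(\xi x)\cdot y+x\cdot(\xi y).
\end{equation}

A class in $H^i(\sC,T')$ involves a finite set $\Sigma$ of words. We may take $\Sigma$ closed under consecutive subwords. Let $E\subset T'$ be spanned by $\Sigma$. Let $\sC_\Sigma\subset\sC$ be spanned by the $\langle w\rangle_k$ with $w\in\Sigma$. The class comes from $H^i(\fh,E)$, where $\fh=\sC_\Sigma^*$ is finite-dimensional and graded by length.

Let $S$ be a finite set of at least $n\max_{w\in\Sigma}|w|$ powers of $\ell$, and put $M_S=\sum_{N\in S}\rho_N(\Q\Sigma)\subset T$. We have
\[
\ev(\rho_Nw)=\sum_{k=1}^{n|w|}t_N^k\langle w\rangle_k.
\]
Hence $M_S$ is a graded $\sC_\Sigma$-comodule. By the Vandermonde determinant, $\ev$ maps $M_S$ onto $\sC_\Sigma$ in each positive degree. So $M_S$ satisfies the hypothesis of Lemma~\ref{lem:nil}.

We now choose modules $M_j=M_{S_j}$ and $\sC$-comodule maps
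\[
\phi_j\colon M_j\otimes\cdots\otimes M_1\otimes E\to T'
\]
extending the inclusion $\phi_0$ of $E$. Suppose that $\phi_j$ is given. Only finitely many words occur in its image. By Lemma~\ref{lem:move}, we can choose $S_{j+1}$ so that all words occurring in $M_{j+1}$ are compatible with them. Put $\phi_{j+1}(x\otimes e)=x\cdot\phi_j(e)$. This is a comodule map by \eqref{eq:leibniz}.

By Lemma~\ref{lem:nil}, our class dies in the source of some $\phi_m$. This proves \eqref{eq:acyclic} and the proposition.\qed

\section{The Steinberg modules of a local ring}\label{sec:st}

\subsection{The Koszul property}
Let $W$ be a free module of rank $n$ over a ring $R$. All summands and all subquotients of flags are required to be free.

Let $\Delta(W)$ be the pointed simplicial set whose $q$-simplices other than the base point are the flags $0=W_0\subset\cdots\subset W_q=W$. Let $X(W)$ be the pointed bisimplicial set
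\[
X(W)_{p,\bullet}=\bigvee_{W=W^1\oplus\cdots\oplus W^p}\Delta(W^1)\wedge\cdots\wedge\Delta(W^p).
\]
Its inner faces take direct sums. In either direction, an outer face which would lower the rank gives the base point.

Put $\St(W)=\wt H_n(\Delta(W))$ and $Z(W)=\wt H_{2n}(X(W))$. Both are spaces of top-dimensional cycles. Direct sum makes $\St$ a graded-commutative algebra. The product of the generators for the lines of a basis is the \emph{apartment} $[v_1,\dots,v_n]$.

\begin{lem}\label{lem:koszul}
Let $R$ be local with infinite residue field.
\begin{enumerate}
\item The reduced homology of $\Delta(W)$ is $\St(W)$, and it is spanned by apartments.
\item The reduced homology of $X(W)$ is $Z(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
We induct on $n$.

(1) The space $\Delta(W)$ is the double suspension of the poset of proper non-zero summands. For a line $L$, consider the subposet of those $W'$ which contain $L$ or for which $W'\oplus L$ is a summand. Any finite subposet lies in it for a general $L$. Without the complements of $L$, it is contractible, by $W'\subset W'+L\supset L$. The link of a complement $H$ is the whole poset for $H$. So the claim follows by induction.

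(2) By (1), $\wt H_{n+p}(X(W))$ is the $p$-th homology of the bar complex of $\St$ at $W$. Its terms are $\bigoplus\St(W^1)\otimes\cdots\otimes\St(W^p)$, with all $W^i\ne0$.

Consider the groupoid of pairs $(W,h)$, where $h\colon W\to R$ is zero or surjective. Give the functors from it to vector spaces the convolution product for direct sum, which is exact. Let $A(W,h)\subset\St(W)$ be spanned by the apartments on each of whose lines $h$ is zero or surjective. This is an algebra. By (1), any chain in the bar complex of $\St$ at $W$ lies in the bar complex of $A$ at $(W,h)$ for a general $h$. So it suffices to show that $\Tor^A_p(\Q,\Q)(W,h)=0$ for $p\ne n$ and $h$ surjective.

Let $A^0\subset A$ be the central subalgebra supported on $h=0$. For $h$ surjective, we claim that
\[
A(W,h)=\bigoplus_{h(v)=1}[v]\cdot\St(\ker h).
\]
The right side spans, by the relation $[v,v']=[v,v'-v]+[v'-v,v']$. The sum is direct, and multiplication by $[v]$ is injective, as one sees from the flags which begin with $Rv$.

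Thus $A=A^0\otimes(\Q\oplus J)$, where $J$ is one-dimensional and supported on $(R,\mathrm{id})$. The change of rings spectral sequence for $A^0\subset A$ reads
\[
J^{\otimes i}\otimes\Tor_j^{A^0}(\Q,\Q)\ \Longrightarrow\ \Tor^A_{i+j}(\Q,\Q).
\]
At $(W,h)$, only the terms with $i\ge1$ contribute. Their second factor is evaluated in rank $n-i<n$. By induction it vanishes unless $j=n-i$.
\end{proof}

\subsection{The top cycles}\label{sec:cycles}
Let $R$ be any ring. A \emph{frame} of $W$ is an ordered decomposition $L=[L_1|\cdots|L_n]$ into lines. The space $Z(W)$ consists of the sums $z=\sum z_LL$ which are killed, for each $i$, by replacing $L_i|L_{i+1}$ with $[L_i,L_{i+1}]\in\St(L_i\oplus L_{i+1})$. Here $[L_i,L_{i+1}]$ is the difference of the flags beginning with $L_i$ and with $L_{i+1}$.

For a basis $v=(v_1,\dots,v_n)$, define recursively
\[
I(v)=\sum_{i=1}^nI(v_1,\dots,\widehat{v_i},\dots,v_n)\,\big|\,\big([v_i-v_{i+1}]-[v_i-v_{i-1}]\big).
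\]
Here $v_{n+1}=0$, and the term $[v_1-v_0]$ is omitted. This is the symbol of an iterated integral on the line.

It lies in $Z(W)$. By induction, only the last two positions need checking. There, removing two non-adjacent vectors in the two possible orders gives opposite terms. Removing two adjacent vectors gives sums of the form $[a,b]+[b,c]+[c,a]=0$.

The recursion also shows that the coefficients of $I(v)$ sum to $1$, and that each of its frames begins with some $[v_j]$.

If $h\colon W\to R$ is surjective on every line of a frame $L$, let $L^h$ be the corresponding basis with $h=1$ on each vector.

\begin{lem}\label{lem:expand}
Let $z\in Z(W)$, and let $h$ be surjective on all lines occurring in $z$. Then $z=\sum_Lz_LI(L^h)$.
\end{lem}

\begin{proof}
Call a line horizontal if $h$ vanishes on it, and transversal if $h$ is surjective on it. Call a frame sorted if its horizontal lines come first. Only these two kinds of lines occur in $I(L^h)$. Its only sorted frame is $L$, with coefficient $1$. So $z'=z-\sum z_LI(L^h)$ is a cycle in which no sorted frame occurs.

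Consider a frame in which a transversal line $L_i$ is followed by a horizontal line $L_{i+1}$. The latter is the only horizontal line in $L_i\oplus L_{i+1}$. In the $i$-th cycle condition, take the coefficient of the flag beginning with $L_i$. It expresses the coefficient of our frame in $z'$ through that of the frame with $L_i,L_{i+1}$ exchanged, and through those of frames with fewer horizontal lines. Induction on the number of horizontal lines, and then on the number of inversions, gives $z'=0$.
\end{proof}

\section{The rank filtration}\label{sec:rank}

\begin{prop}\label{prop:rank}
Let $R$ be as in \S\ref{sec:words}, and let $n\ge2$. The map $H^i(\ov\Q(n)(R))\to V^i_n(R)$ is zero for $i\ge2$. For $i=1$, its image lies in $D_{n-1}\sL_n$.
\end{prop}

\subsection{Removing the low ranks}
For any ring $R$, let $Y_{p,q}(R)$ be the groupoid of $p$-tuples of finite free modules, each with a flag of length $q$. This is the bar construction, for direct sum, on Waldhausen's $S_\bullet$-construction. Let $Y(R)$ be its realization. For $R$ local, it is $\Omega^\infty(K(R)[2])$.

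The group $B=BR^\times$ acts on $Y$. From \eqref{eq:orbits} we get natural maps
\begin{equation}\label{eq:char}
\wt C_*(Y)_{hB}\longrightarrow(K_\Q)_{hB}[2]\longrightarrow\bL_n[2n+2].
\end{equation}

For $R$ local, the first map is surjective on homology. To see this, use the equivariant endomorphism $\theta$ induced by $W\mapsto W\oplus W$. It is multiplication by $2$ on $K$. It acts by $2^j$ on the summand $\Sym^j$ of $\wt H_*(Y)=\Sym^{\ge1}(K_{*-2}(R)_\Q)$. So $\theta-2$ is invertible on the fiber of the first map, before and after taking orbits. The boundary map therefore vanishes.

Filter $Y$ by total rank, and put $G_a=GL_a(R)/R^\times$. For $a\ge1$,
\begin{equation}\label{eq:graded}
\wt C_*(F_aY/F_{a-1}Y)_{hB}=\wt C_*(X(R^a))_{hG_a}.
\end{equation}

\begin{lem}
The restriction of \eqref{eq:char} to $F_{n-1}Y$ is null-homotopic, naturally in $R$.
\end{lem}

\begin{proof}
Let $U$ be a product of affine spaces and groups $GL_a$ with $a<n$, over $\Z$. The algebra $\sA(U)$ is free over $\sA(\Z)$ on classes of odd degree, of weights $1,\dots,a$ for each factor $GL_a$. Hence $\bL_n(U)=\bL_n(\Z)$.

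The isomorphism classes in $F_{n-1}Y_{p,q}$ are the $p\times q$ matrices of natural numbers with sum at most $n-1$. They form a bisimplicial set $Y^0$ of dimension at most $2n-2$. The automorphism group $H$ of each object is a scheme of the above kind. The space $(BH)_{hB}$ is the realization of the schemes $(H\times\G_m^j)^i$, which are also of this kind because $n\ge2$.

By Yoneda's lemma, the homotopy classes of natural maps $\wt C_*(F_{n-1}Y)_{hB}\to\bL_n[2n+2]$ form the group
\[
\wt H^{2n+2}(Y^0,\bL_n(\Z))=\wt H^{2n+1}(Y^0,\sL_n(\Z))=0.\qedhere
\]
\end{proof}

Fix such a null-homotopy. It gives a natural map $\wt C_*(Y/F_{n-1}Y)_{hB}\to\bL_n[2n+2]$. Restricting to the top cycles in rank $n$, we obtain maps
\[
\lambda_j\colon H_j(G_n,Z(R^n))\longrightarrow V_n^{2-j}(R),
\]
natural in all rings $R$.

Now let $R$ be local with infinite residue field. By Lemma~\ref{lem:koszul}, the complex \eqref{eq:graded} is $Z(R^a)_{hG_a}[2a]$. Hence $H^i(\ov\Q(n)(R))\to V^i_n(R)$ is zero for $i\ge3$. For $i=1,2$, its image lies in that of $\lambda_{2-i}$.

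\subsection{Proof of Proposition~\ref{prop:rank}}
Write $G=G_n$ and $Z=Z(R^n)$. A basis $v$ defines an element $\{v\}\in G$. By Lemma~\ref{lem:expand}, the map $\Q[G]\to Z$ sending $\{v\}$ to $I(v)$ is surjective. So $H_0(G,Z)$ is spanned by a class defined over $\Z$. Since $V^2_n(\Z)=0$, we get $\lambda_0=0$.

It remains to treat $\lambda_1$. For a basis $v$ and a linear form $h$, put $x_0=0$ and $x_i=h(v_i)$. Call $h$ \emph{general} for $v$ if, for distinct $i,j,k$, the difference $x_i-x_j$ is a unit and $(x_i-x_k)/(x_j-x_k)$ has infinite order in $\kappa^\times$.

Finitely many bases always admit a common general form. Indeed, their reductions are defined over an infinite finitely generated subfield of $\kappa$. This subfield has only finitely many roots of unity, so we need only avoid finitely many hyperplanes over it.

Let $Q$ be the kernel of $\Q[G]\to Z$, so that $H_1(G,Z)=\ker(Q_G\to\Q)$. Write $I(v)=\sum z_LL$. For $h$ general, Lemma~\ref{lem:expand} gives an element
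\[
r(v,h)=\{v\}-\sum_Lz_L\{L^h\}\in Q.
\]
These elements span $Q$. Indeed, if $\sum a_i\{v^i\}\in Q$ and $h$ is general for all $v^i$, then $\sum a_i\{v^i\}=\sum a_ir(v^i,h)$.

Since $\sum z_L=1$, each $r(v,h)$ defines a class in $H_1(G,Z)$. This class depends only on $x=(x_0,\dots,x_n)$. Its construction only requires the $x_i-x_j$ to be units. So it is the pull-back of a class defined over the coordinate ring of $C_{n+1}$.

By naturality and Lemma~\ref{lem:conf}, $\lambda_1(r(v,h))$ is the sum of a fixed element $c\in\sL_n(\Z)$ and a combination of correlators
\[
\Cor(x_j,x_{i_1},\dots,x_{i_n})=\Cor(0,x_{i_1}-x_j,\dots,x_{i_n}-x_j),\qquad i_r\ne j.
\]
As $h$ is general, each of these is $[w]_1$ for an admissible word $w$ of length $n-1$. Thus $\lambda_1(r(v,h))\equiv c$ modulo $D_{n-1}\sL_n$.

Finally, choose $h'$ general for $v$ and for all the bases $L^h$. By Lemma~\ref{lem:expand},
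\[
r(v,h')-r(v,h)=\sum_Lz_L\,r(L^h,h').
\]
Applying $\lambda_1$ gives $c-c\equiv c$. So $c\equiv0$, and the image of $\lambda_1$ lies in $D_{n-1}\sL_n$.\qed

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:rel}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $R$ is as in \S\ref{sec:words}. Weight one is clear from (M2). We show by induction on $n\ge2$ that
\[
V^{\ge2}_n=0,\qquad\sL_n=D_{n-1}\sL_n,\qquad H^{\ge2}(\ov\Q(n))=0.
\]

Let $\sB$ be the subalgebra of $\Sym(\bigoplus_{j\ge2}V_j)$ generated by $V_2,\dots,V_{n-1}$ and $D_{n-1}\sL_n$. It is stable under $d$. By induction its generators have degree at most one, and those of degree one form the coalgebra $\sM$ of Proposition~\ref{prop:cofree}. We claim that its weight $n$ part $\sB(n)$ has no cohomology in degrees $\ge2$.

By the spectral sequence for the number of factors in a monomial, we may replace $d$ by its quadratic part. This acts as $\delta$ on $\sM$. It sends a generator of degree $\le0$ to products which have at least one factor of degree $\le0$. So it either raises the number of such factors in a monomial, or keeps their number and lowers their total weight. Filter by these two quantities. The graded pieces are tensor products of a vector space in degrees $\le0$ with a part of $(\Lambda^*\sM,\delta)$ of weight $\le n$. The claim now follows from Proposition~\ref{prop:cofree}.

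The quotient $\ov\Q(n)/\sB(n)$ is $V_n/D_{n-1}\sL_n$, with zero differential. For $i\ge1$, consider the exact sequence
\[
H^i(\sB(n))\to H^i(\ov\Q(n))\to(V_n/D_{n-1}\sL_n)^i\to H^{i+1}(\sB(n))=0.
\]
The middle map is zero by Proposition~\ref{prop:rank}. This gives all three assertions in weight $n$, and so proves (1), (2) and (4). Proposition~\ref{prop:cofree} now applies for every $n$ and gives $H^2(\ov\sL,\Q)=0$. For a positively graded Lie coalgebra, this is equivalent to cofreeness.

A strictly henselian ring satisfies (a) for any prime $\ell$ invertible in it. So only the case where $\kappa$ is algebraic over a finite field remains. Let $\fm$ be the maximal ideal, and let $R'$ be the strict henselization of $R[t]$ at $\fm[t]$. The theorem holds for $R'$.

The ring $R'$ is a filtered colimit of smooth $R$-algebras with non-empty closed fiber. Each of them retracts onto $R$, because $R$ is strictly henselian. Our functors commute with filtered colimits. So an element of $V^i_n$, $H^i(\ov\Q(n))$ or $H^2(\ov\sL,\Q)$ which vanishes over $R'$ vanishes over $R$. In the same way, an expression through correlators over $R'$ gives one over $R$.
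\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Let $R_\bullet$ be the simplicial ring in which $R_m$ is the fiber product of $m+1$ copies of $R$ over $R/\fa$. Each $R_m$ is strictly henselian, and so is $R/\fa$.

For a smooth $\Z$-algebra $S$, the map $\mathrm{Hom}(S,R)\to\mathrm{Hom}(S,R/\fa)$ is surjective by Hensel's lemma. Its \v Cech nerve is $\mathrm{Hom}(S,R_\bullet)$. So every functor left Kan extended from smooth algebras takes $R_\bullet\to R/\fa$ to a colimit diagram. Relative tensor products and indecomposables commute with geometric realizations. Hence
\begin{equation}\label{eq:cech}
|\ov\Z(n)(R_\bullet)|\simeq\ov\Z(n)(R/\fa),\qquad|\bL_n(R_\bullet)|\simeq\bL_n(R/\fa).
\end{equation}

Rationally, all terms lie in degrees $\le1$ by Theorem~\ref{thm:main}. So $H^1$ at $R/\fa$ is the coequalizer of the two maps from $H^1$ at $R_1$ to $H^1$ at $R$. For $\ov\Q(n)$, this gives surjectivity on $H^1$, and hence (1). For $\bL_n$, it gives (2), because $\sL_n(R_1)$ is spanned by correlators.
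\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
The hypothesis and Theorem~\ref{thm:main}(1) give $V_j(R)=\sL_j(R)$ for $j\le n$. So $\Q(n)(R)$ is the weight $n$ part of $\Lambda^*\sL(R)$. The displayed complex is a subcomplex of it, by the co-Jacobi identity. Filter both by the number of factors of weight one. By Theorem~\ref{thm:main}(3), the inclusion is a quasi-isomorphism on the graded pieces.

Finally, $K_*(A)_\Q=K_*(R)_\Q^\Gamma$ by transfers, and taking invariants is exact on discrete rational $\Gamma$-modules.
\end{proof}

\section{The integral theorem}\label{sec:int}

We now prove Theorem~\ref{thm:int}. It suffices to bound the exponent after inverting $q$, for $q=2$ and for $q=3$. We fix $q$ and invert it throughout.

We work with hypercomplete \'etale sheaves of spectra on affine schemes of finite type over $\Z$. Strictly henselian rings give a conservative family of points. For a functor commuting with filtered colimits, the stalk of the associated sheaf at $R$ is its value on $R$.

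\subsection{Small sheaves}
Call a bounded below sheaf $\sF$ \emph{small} if for each $i$ there is an integer $e\ge1$ with the following property. For every filtered system $(T_\alpha)$ of sheaves of $\Z[1/q]$-modules, $e$ kills the kernel and the cokernel of
\[
\varinjlim\,[\sF,T_\alpha[i]]\longrightarrow[\sF,\varinjlim T_\alpha[i]].
\]
We use four formal properties.
\begin{enumerate}
\item Small sheaves are closed under shifts and cofibers. They are also closed under retracts in the homotopy category with morphism groups tensored with $\Q$.
\item A sheaf is small if it agrees with some small sheaf in each finite range of degrees.
\item A bounded below sheaf is small if each of its homotopy sheaves has finite exponent.
\item For $U$ affine of finite type, $\Sigma^\infty U_+$ is small, and tensoring with it preserves smallness. This holds because cohomology and higher direct images along $U$ commute with filtered colimits.
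\end{enumerate}

\begin{lem}\label{lem:small}
The sheaf $\ov\Z(n)$ is small.
\end{lem}

\begin{proof}
By homological stability for local rings with infinite residue field \cite{NS}, $\Sigma^\infty BGL^+$ agrees with some $\Sigma^\infty BGL_a$ in each finite range. So the suspension spectra of the powers of $BGL^+$ are small. Hence so are those of its iterated bar constructions. Their desuspensions approximate $\tau_{\ge1}K$, so $K$ is small.

By (M2), $K$ agrees with $K/\Fil^m$ in degrees below $m$. By (M1), $\psi^q$ acts by distinct scalars on the finitely many graded pieces of $K/\Fil^m$. So this filtration splits once morphism groups are tensored with $\Q$. Letting $m$ grow, we see that every $\Z(j)$ is small.

By the bar construction, $\ov\Z(n)$ is a finite extension of shifts of the complexes
\[
\Z(j)\otimes\Sym^{a_1}(\G_m[-1])\otimes\cdots\otimes\Sym^{a_r}(\G_m[-1]).
\]
By the Breen--Deligne resolution, each symmetric power is built from the $\Z[\G_m^s]$, with finitely many cells in each degree. So these complexes are small.
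\end{proof}

\subsection{Proof of Theorem~\ref{thm:int}}
By Theorem~\ref{thm:main}(4), the cohomology sheaves of $\sF=\ov\Z(n)$ in degrees $\ge2$ are torsion. Let $H$ be the highest non-zero one, in degree $i\ge2$. It is the union of its subsheaves ${}_NH$ of $N$-torsion elements.

By Lemma~\ref{lem:small}, a non-zero multiple of the canonical map $\sF\to H[-i]$ factors through some ${}_NH[-i]$. So $H$ has finite exponent. Then $\tau^{<i}\sF$ is small, and we can repeat the argument. After finitely many steps we obtain one integer which kills $H^i(\ov\Z(n)(R))$ for all $i\ge2$ and all strictly henselian $R$.

For the relative groups, it remains to bound the cokernel of $H^1(\ov\Z(n)(R))\to H^1(\ov\Z(n)(R/\fa))$. By \eqref{eq:cech}, it is filtered by subquotients of the groups $H^{1+m}(\ov\Z(n)(R_m))$ with $m\ge1$. The number of non-zero groups among these, and their exponents, are bounded in terms of $n$ alone. This completes the proof.\qed

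\end{document}
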